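# Absolutely continuous spectrum for inertial waves in rotating containers in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the small oscillations of an ideal fluid filling a smooth rotating container $\Omega\subset\mathbb R^3$. In an ellipsoid the eigenmodes form a basis. We prove that this fails in every spherical shell, and in an open and dense set of containers with strictly convex outer wall, with no symmetry assumed. In these containers the Poincaré operator has absolutely continuous spectrum, and the positive Sobolev norms of a generic smooth solution diverge. The proof rests on an escape function for the reflection of rays at the wall, which we construct by combining contact geometry and dynamical systems.

## 1 Introduction

In this paper we show that a rotating fluid typically sends energy to arbitrarily small scales, already at the linear level. We consider the Euler equation linearized at a rigid rotation,
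$$
\partial_t u+e_3\times u+\nabla q=0,\quad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u\cdot n=0\ \text{ on }S. \tag{1.1}
$$
Here $\Omega\subset\mathbb R^3$ is a *container*: a bounded connected open set with smooth boundary $S$ and outer normal $n$. Let $\mathcal H\subset L^2(\Omega;\mathbb C^3)$ be the orthogonal complement of $\nabla H^1(\Omega)$, let $\Pi$ be the orthogonal projection onto $\mathcal H$, and put $Ju=e_3\times u$. The solutions of (1.1) are $u(t)=e^{it\mathcal P}u_0$, where
$$\mathcal P:=\Pi\, iJ:\mathcal H\to\mathcal H$$
is the *Poincaré operator*. It is selfadjoint, has norm at most one and preserves Sobolev regularity. Its eigenfunctions are the *inertial modes*.

In an ellipsoid the inertial modes form a basis [2, 5], so every solution is almost periodic. Whether they are complete in other containers is a question going back at least to Greenspan [10]. The main test case is the spherical shell, the standard model of a planetary core, where a negative answer has long been expected [20, 21]. To our knowledge, incompleteness has been proved neither for the shell nor for any open set of three-dimensional containers. Informally, our result is the following.

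**Theorem 1.1.** *In every spherical shell, and in a "generic" container with strictly convex outer wall, $\mathcal P$ has absolutely continuous spectrum. In particular the inertial modes are not complete.*

The precise statement is Theorem 1.4.

The strategy comes from the work of Langella, Maspero and Rotolo [14] on perturbed harmonic oscillators, which builds on Colin de Verdière [3]. They project the Hamiltonian flow of a symbol of degree zero onto a surface in a contact manifold. Volume-contracting attractors of the projected flow, together with their repellors, give an escape function and hence a Mourre estimate. Contact geometry then shows that the required dynamics can be produced by a small change of the symbol.

In our problem the projected flow is replaced by a billiard map, which is a contact transformation of a three-dimensional manifold. This causes two difficulties.

First, the billiard map has singularities and we control it only near one attractor, so no Mourre estimate is available. We use instead an escape function defined near the attractor. It yields a stationary wave carrying a nonzero energy flux to infinite wavenumber, and we show that such a wave forces absolutely continuous spectrum.

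Second, the genericity theorem of Peixoto used in [14] has no analogue in this dimension. We create the attractor among the low-frequency rays trapped along the equator of the container, whose dynamics is close to an explicit integrable map.

**Related literature.** The spectral theory of (1.1) and of its scalar analogue was developed in the school of Sobolev and by Ralston. Continuous spectrum was found in two-dimensional reductions and in special containers, for instance with edges [1, 19, 23]. Ray attractors were studied by Maas and Lam [15] in planar basins, and by Rieutord, Georgeot and Valdettaro [20] in the shell. The closed ray used in Appendix A is the equatorial attractor known from the shell literature. The attraction of three-dimensional rays to meridian planes was observed in [18], and attractors without symmetry were found numerically in [8].

The rigorous microlocal theory began with operators of order zero on closed manifolds [3, 4, 7]. Related abstract results on growth of Sobolev norms are in [16]. The closest result to ours is that of Dyatlov, Wang and Zworski [6]. They treat planar domains whose chess billiard is a Morse–Smale circle diffeomorphism. Their conclusion, a limiting absorption principle, is finer than ours, but their hypothesis is global and two-dimensional.

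The contact nature of billiards of light rays is due to Khesin and Tabachnikov [13]. Our estimate (5.5) is a discrete form of Melrose's radial estimate [17], and Lemma 2.1 is in the spirit of subordinacy theory [9].

### 1.1 Main result

Fix a frequency $\lambda=\sin\theta\in(0,1)$, and put
$$
c:=\tan\theta,\qquad G:=\operatorname{diag}\Big(\frac{\lambda}{1-\lambda^2},\frac{\lambda}{1-\lambda^2},-\frac1\lambda\Big).
$$
A covector $\xi\neq0$ is *null* if $G\xi\cdot\xi=0$. It travels along a straight *ray* with velocity $G\xi$, which makes the angle $\theta$ with the vertical. A point of $S$ is *critical* if $n$ is null there.

**Definition 1.2 (Billiard map).** A covector $(x,\eta)\in T^*S\setminus0$ is *hyperbolic* if $x$ is not critical and $\eta$ is the restriction to $T_xS$ of two distinct null covectors $\xi_\pm$. These differ by a multiple of $n$, and we label them so that
$$m(x,\eta):=n\cdot G\xi_-=-\,n\cdot G\xi_+>0 .$$
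The covector is *regular* if, moreover, the ray leaving $x$ with velocity $G\xi_+$ first returns to $S$ transversally, at a non-critical point $x'$. In this case we set $\beta(x,\eta):=(x',\xi_+|_{T_{x'}S})$.

The map $\beta$ commutes with positive dilations. It therefore induces a map $\tilde\beta$ on an open subset of the cosphere bundle $\Sigma:=(T^*S\setminus 0)/\mathbb R_+$. We identify subsets of $\Sigma$ with cones.

**Definition 1.3 (Escape function).** An *escape function at frequency $\lambda$* is a smooth function $\rho>0$ on $T^*S\setminus0$, homogeneous of degree one, together with a nonempty open set $\mathcal U\subset\Sigma$, such that $\overline{\mathcal U}$ consists of regular covectors and
$$
\tilde\beta(\overline{\mathcal U})\subset\mathcal U,\qquad \rho\circ\beta>\rho\ \text{ on }\overline{\mathcal U}. \tag{1.2}
$$
We denote by $\mathcal V$ the set of containers which have an escape function at some frequency.

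Two containers are $C^k$-close if one boundary is a $C^k$-small normal graph over the other. Let $\mathcal C$ be the set of containers whose outer boundary component has positive Gauss curvature. Inner cores of any shape are allowed. Let $\mathcal R\subset\mathcal C$ be the set of convex ones which are invariant under rotations about the vertical axis. With the $C^\infty$ topology, $\mathcal R$ is a Baire space.

**Theorem 1.4.**

(i) **Genericity:** *$\mathcal V$ is open in the $C^1$ topology, and $\mathcal V\cap\mathcal C$ is dense in $\mathcal C$ in the $C^2$ topology.*

(ii) **Instability:** *if $\Omega$ has an escape function at $\lambda$, then $\sigma_{ac}(\mathcal P)$ contains a neighbourhood of $\pm\lambda$. Moreover, for $u_0$ in an open and dense subset of $\mathcal H\cap C^\infty(\overline\Omega)$,*
$$\lim_{|t|\to\infty}\|u(t)\|_{H^s}=+\infty\qquad\text{for every }s>0 .$$

(iii) **Spherical shells:** *for every $r\in(0,1)$ the shell $\{r<|x|<1\}$ belongs to $\mathcal V$. Its absolutely continuous spectrum contains an interval with left endpoint $\frac12\sqrt{1-r}$.*

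(iv) **Containers of revolution:** *$\sigma_{ac}(\mathcal P)=[-1,1]$ for a residual set of containers in $\mathcal R$.*

By (i) and (iii), the conclusion for the shell survives every $C^1$-small deformation of the two spheres. By (iv), arbitrarily small smooth deformations of the ball have absolutely continuous spectrum filling $[-1,1]$.

We do not prove $C^\infty$ density outside $\mathcal R$. We also do not exclude embedded singular spectrum, and we give no rate of growth.

**Plan of the paper.** Section 2 contains the tools and an abstract criterion for absolutely continuous spectrum. In Section 3 we construct escape functions from closed rays. In Section 4 we prove (i) and the dynamical part of (iv). In Section 5 we prove (ii), and deduce (iii) and (iv).

## 2 Preliminaries and abstract results

### 2.1 Symbolic calculus

We denote by $\Psi^k$ the pseudodifferential operators of order $k$ on $S$, and by $\operatorname{sym}$ the principal symbol. An operator is *smoothing* if it maps $\mathcal D'(S)$ continuously into $C^\infty(S)$ or $C^\infty(\overline\Omega)$. We write $\equiv$ for equality modulo such operators. We use the following standard facts; see [11, Ch. 18 and 25] and [22, Ch. XII].

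**(F1)** A Fourier integral operator of order $k$ associated with a homogeneous canonical diffeomorphism $\beta$ maps $H^s$ to $H^{s-k}$. It is microlocally invertible where it is elliptic. If $B$ is such an operator of order $0$ and $Q\in\Psi^k$, then $B^*QB\in\Psi^k$ and
$$\operatorname{sym}(B^*QB)=\operatorname{sym}(B^*B)\,\big(\operatorname{sym}(Q)\circ\beta\big).$$

**(F2)** The essential norm on $L^2$ of a classical $Q\in\Psi^0$ is $\max|\operatorname{sym}Q|$. If $Q\in\Psi^0$ is symmetric and $\operatorname{sym}Q\ge0$, then $\langle Qw,w\rangle\ge-C\|w\|^2_{H^{-1/2}}$.

**(F3)** Let $\Lambda\in\Psi^1$ be positive and elliptic, with principal symbol $\rho$. If $a$ is a symbol of order $0$ on $\mathbb R$, then $a(\Lambda)\in\Psi^0$, with symbol $a(\rho)$ modulo order $-1$.

The remainders and constants in these statements are uniform over bounded families of symbols.

**(F4)** For $(x_0,\eta_0)\in T^*S\setminus0$ there are smooth *wave packets* $f_h$, with $\|f_h\|_{L^2}=1$ and $f_h\rightharpoonup0$ as $h\to0$, such that for every classical $Q\in\Psi^k$
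$$h^kQf_h=\operatorname{sym}(Q)(x_0,\eta_0)f_h+o_{L^2}(1).$$
If $B$ is a Fourier integral operator whose canonical map moves every base point, then $\langle Bf_h,f_h\rangle=O(h^\infty)$.

### 2.2 An abstract criterion

**Lemma 2.1.** *Let $\mathcal P$ be a bounded selfadjoint operator on $\mathcal H$, and let $\mathcal K\subset\mathcal H$ be a Hilbert space with Hilbert–Schmidt embedding. Let $I$ be an open interval. Suppose that for every $\lambda\in I$ there are $f\in\mathcal K$ and $v_\varepsilon\in\mathcal H$ such that, as $\varepsilon\to0^+$,*
$$
\|v_\varepsilon\|=O(\varepsilon^{-1/2}),\qquad \|(\mathcal P-\lambda)v_\varepsilon-f\|=O(\varepsilon^{1/2}),\qquad \liminf|\operatorname{Im}\langle f,v_\varepsilon\rangle|>0. \tag{2.1}
$$
*Then $I\subset\sigma_{ac}(\mathcal P)$.*

*Proof.* Put $y=(\mathcal P-\lambda-i\varepsilon)^{-1}f$ and $r=(\mathcal P-\lambda)v_\varepsilon-f$. Then
$$\langle f,v_\varepsilon\rangle=\langle y,f\rangle+\langle y,r+i\varepsilon v_\varepsilon\rangle,\qquad |\operatorname{Im}\langle y,f\rangle|=\varepsilon\|y\|^2 .$$
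Hence $|\operatorname{Im}\langle f,v_\varepsilon\rangle|\le\varepsilon\|y\|^2+C\varepsilon^{1/2}\|y\|$, and so $\liminf\varepsilon\|y\|^2>0$.

Let $\nu$ be the sum of the spectral measures of the elements of an orthonormal basis of $\mathcal K$. It is a finite measure, and the spectral measure of $f$ is at most $\|f\|_{\mathcal K}^2\,\nu$. Therefore
$$\liminf_{\varepsilon\to0}\int\frac{\varepsilon\,d\nu(t)}{(t-\lambda)^2+\varepsilon^2}>0\qquad\text{for every }\lambda\in I .$$
By Fatou's theorem this integral converges to $\pi\,d\nu/d\lambda$ almost everywhere. Thus $d\nu/d\lambda>0$ almost everywhere on $I$. $\square$

### 2.3 Contact geometry of the billiard map

Since $\xi_+(-\eta)=-\xi_-(\eta)$, the involution $\eta\mapsto-\eta$ conjugates $\beta$ to $\beta^{-1}$. Moreover $x'=x+tG\xi_+$ with $\xi_+$ null, so $\xi_+\cdot dx'=\xi_+\cdot dx$. Hence $\beta$ preserves the Liouville form.

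For $\rho>0$ homogeneous of degree one, $\alpha=\rho^{-1}\eta\cdot dx$ is a contact form on $\Sigma$, and
$$
\tilde\beta^*\alpha=\frac{\rho}{\rho\circ\beta}\,\alpha. \tag{2.2}
$$
So the inequality in (1.2) says that $\tilde\beta$ contracts the volume $\alpha\wedge d\alpha$. This is the analogue of weak hyperbolicity in [3, 14].

A *closed ray* is an orbit of regular covectors with $\beta^p\eta=\mu\eta$ for some $p\geq 1$ and $\mu>0$. We take $p$ minimal and call $\mu$ the *multiplier*. The reversed ray has multiplier $1/\mu$.

By (2.2), $D\tilde\beta^p$ preserves the contact plane and has determinant $1/\mu$ on it. It acts on the quotient line by $1/\mu$. The closed ray is *elliptic* if the eigenvalues on the contact plane are not real.

The next lemma plays the role that Gray's theorem has in [14].

**Lemma 2.2.** *Suppose that a closed ray with multiplier $\mu$ hits $x\in S$ once per period. For $t$ near $1$ there is a deformation of $S$, supported near $x$ and tending to zero in $C^\infty$ as $t\to1$, for which the same polygon is a closed ray with multiplier $t\mu$.*

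*Proof.* The normal at $x$ is parallel to $\xi_+-\xi_-$. Keep $x$ fixed and tilt $S$ so that the normal becomes parallel to $t\xi_+-\xi_-$. Then $\xi_-$ is reflected into $t\xi_+$, and the other reflections are unchanged. $\square$

## 3 Construction of the escape function

**Proposition 3.1.** *Let $K\subset\Sigma$ be a nonempty compact set of regular covectors, invariant and asymptotically stable under $\tilde\beta$. If $|\beta^p\eta|>|\eta|$ on $K$ for some $p\ge1$, then there is an escape function at $\lambda$.*

*Proof.* Near $K$ put $\rho=\prod_{j=0}^{p-1}|\beta^j\eta|^{1/p}$, and extend $\rho$ to a positive homogeneous function. On $K$, and hence near $K$,
$$\rho\circ\beta/\rho=\big(|\beta^p\eta|/|\eta|\big)^{1/p}>1 .$$
Since $K$ is asymptotically stable, it has arbitrarily small neighbourhoods $\mathcal U$ with $\tilde\beta(\overline{\mathcal U})\subset\mathcal U$. $\square$

**Corollary 3.2.** *There is an escape function at $\lambda$ if there is a closed ray with multiplier $\mu\ne1$ satisfying one of the following conditions.*

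(a) *It is elliptic.*

(b) *$\Omega$ is rotationally symmetric, the ray lies in a meridian plane, and none of its vertices is on the axis.*

*Proof.* Reversing the ray if necessary, we assume $\mu>1$.

(a) The eigenvalues of $D\tilde\beta^p$ have moduli $\mu^{-1},\mu^{-1/2},\mu^{-1/2}$. Take for $K$ the orbit itself.

(b) Let $K$ be the union of the rotated copies of the orbit. Near a vertex write $\eta=\tau\,dt+\eta_\phi\,d\phi$, where $t$ is meridian arclength and $\phi$ is the azimuth. The return map commutes with rotations, so it induces a map of the variables $(t,w)$, where $w=\eta_\phi/\tau$.

The angular momentum $\eta_\phi$ is conserved, so $w'=w\tau/\tau'$. On $\{w=0\}$ we have $\tau'dt'=\tau\,dt$. The Jacobian at the fixed point is therefore triangular, with both diagonal entries equal to $1/\mu$. Hence $K$ is asymptotically stable, and $|\beta^p\eta|=\mu|\eta|$ on it. $\square$

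The proof also shows that the multiplier of a meridian closed ray is the inverse of the derivative of the planar return map. The following example is verified in Appendix A.

**Lemma 3.3.** *For every $r\in(0,1)$ there is $\delta>0$ such that the shell $\{r<|x|<1\}$ has a closed ray as in Corollary 3.2(b) whenever $0<\lambda-\frac12\sqrt{1-r}<\delta$.*

## 4 Genericity of the set $\mathcal V$

### 4.1 The set $\mathcal V$ is open

**Proposition 4.1.** *The existence of an escape function is an open condition on $(\Omega,\lambda)$, for the $C^1$ topology on $\Omega$.*

*Proof.* Identify a nearby boundary with $S$ through the normal graph. The definitions of regularity and of $\beta$ involve only points and tangent planes of the boundary, and all the intersections involved are transversal. So the compact set $\overline{\mathcal U}$ remains regular, and $\beta$ changes little on it in $C^0$. Both conditions in (1.2) persist, with the same $\rho$ and $\mathcal U$. $\square$

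### 4.2 The set $\mathcal V$ is dense

**Proposition 4.2.** *Every $\Omega\in\mathcal C$ is a $C^2$ limit of containers having an elliptic closed ray with multiplier different from $1$.*

With Corollary 3.2(a) and Proposition 4.1, this proves Theorem 1.4(i).

*Proof.* We fix a small $\delta>0$, and then take $c=\tan\theta$ small depending on $\delta$.

**Step 1: coordinates near the equator.** The horizontal projection of the outer wall is bounded by a smooth convex curve $\gamma(s)$, parametrized by arclength, with inner normal $\nu(s)$. Write $x=(\gamma(s)+y\nu(s),x_3)$. Near the equator $\{n\cdot e_3=0\}$, the container is given by $y>\varphi(s,x_3)$, where
$$\varphi=\tfrac12\kappa(s)\big(x_3-z(s)\big)^2+O\big(|x_3-z(s)|^3\big),\qquad\kappa>0 .$$
Introduce coordinates $(\sigma,Y,Z)$ by
$$d\sigma=\kappa\,ds,\qquad y=c^2Y/\kappa,\qquad x_3=z+cZ/\kappa .$$
On $|Z|\le3$ the wall is $Y=\frac12Z^2+O(c)$. In this proof $O(c)$ denotes $c$ times a function which is smooth up to $c=0$.

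Let $(Z_0,Z_1,Z_2)=(0,\sqrt3,-\sqrt3)$, with indices modulo $3$. Let $\zeta\in C_c^\infty(-\frac12,\frac12)$ equal $1$ near $0$. We add to the height $Y$ of the wall the function
$$
\omega(\sigma,Z)=\sum_{i=0}^2 b_i(\sigma)(Z-Z_i)\zeta(Z-Z_i)+\frac k2Z^2\zeta(Z),\qquad|k|\le\delta. \tag{4.1}
$$
This changes $\varphi$ by $c^2\omega/\kappa$. Each derivative in $(s,x_3)$ costs at most a factor $C/c$. So the $C^2$ size of the deformation is at most $C(\delta+\sum\|b_i\|_{C^2})$, with $C$ independent of $c$.

**Step 2: the billiard map.** The displacement from $(\sigma,Y,Z)$ to $(\sigma+c^2t,Y',Z')$ has horizontal and vertical parts
$$\frac{c^2}{\kappa}\big(t\gamma'+(Y'-Y)\nu+O(c)\big),\qquad \frac c\kappa\big(Z'-Z+O(c)\big).$$
The two points lie on a common ray if and only if
$$t^2+(Y'-Y)^2-(Z'-Z)^2=O(c)$$
for a suitable remainder. Take both points on the wall, with $(Z,Z')$ near $(Z_i,Z_{i+1})$. Then this equation has a smooth positive solution $t=\ell(\sigma,Z,Z')$, which at $c=0$ equals $\sqrt{(Z'-Z)^2-(Y'-Y)^2}$.

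In the limit $c=0$, $\omega=0$, these chords lie inside the parabolic cylinder $Y>\frac12Z^2$ and are transversal to its boundary. Their endpoints are non-critical, because $|Z_i|\neq1$. They therefore correspond to regular covectors when $c$ and $\omega$ are small.

The covector of the chord from $x$ to $x'$ is a positive multiple of $G^{-1}(x'-x)$. Hence $(-\eta,\eta')$ is conormal to the set of pairs joined by a ray, that is, proportional to $d(\sigma'-\sigma-c^2\ell)$. Write $\eta=\tau(d\sigma-c^2P\,dZ)$. We have $\tau>0$, because $t>0$ and the vertical component of a null covector is $c$ times its horizontal length, up to sign. Then $\tilde\beta$ is given by
$$
\sigma'=\sigma+c^2\ell,\qquad P=-\frac{\partial_Z\ell}{1+c^2\partial_\sigma\ell},\qquad P'=\partial_{Z'}\ell. \tag{4.2}
$$

For $c=0$ and $\omega=0$ we have
$$\ell=|Z'-Z|\sqrt{1-(Z+Z')^2/4},\qquad \partial_Z\partial_{Z'}\ell\ne0 .$$
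Put $(Z+Z')/2=\sin\vartheta$, where $\cos\vartheta$ has the sign of $Z'-Z$, and define $a>0$ by $Z'-Z=2a\cos\vartheta$. Then (4.2) gives $P+iZ=e^{i\vartheta}(1-ia)$ and $P'+iZ'=e^{i\vartheta}(1+ia)$. In the variable $w=P+iZ$, the limit map is thus
$$
w\longmapsto e^{2i\arccos(1/|w|)}\,w. \tag{4.3}
$$
The orbit of $w=2$ has period three and passes through $Z_0,Z_1,Z_2$.

**Step 3: a closed ray.** The closed curves $\Gamma_i=\{Z=Z_i\}$ on the wall do not depend on $\omega$. The chords from $\Gamma_i$ to $\Gamma_{i+1}$ define circle diffeomorphisms, also independent of $\omega$.

Consider the incoming and the outgoing chord at a point of $\Gamma_i$. They are consecutive legs of a ray exactly when they give the same value of $P$ there. The difference $P^{\rm in}-P^{\rm out}$ depends on $\omega$ only through the tangent plane at that point, hence only through the number $b_i(\sigma)$. It is a smooth function of $(\sigma,b_i,c)$.

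At $c=0$ we have $\partial_Y\ell=-\partial_{Y'}\ell=(Y'-Y)/\ell$. On the three chords this quantity equals $\sqrt3$, $0$ and $-\sqrt3$. So at $c=0$
$$P^{\rm in}-P^{\rm out}=2\sqrt3\,b_0,\qquad -\sqrt3\,b_1,\qquad -\sqrt3\,b_2$$
on $\Gamma_0,\Gamma_1,\Gamma_2$ respectively. By the implicit function theorem there are $b_i=O(c)$, independent of $k$, for which all three differences vanish identically. We fix this choice.

Every chain of these chords is now a ray. The return map to $\Gamma_0$ is
$$\sigma\mapsto\sigma+c^2\big(3\sqrt3+O(c)\big).$$
Its rotation number is positive, depends continuously on $c$, and tends to zero with $c$. It is therefore rational for arbitrarily small values of $c$. For such $c$ we obtain a closed ray with $3N$ distinct vertices, for some $N$, and this ray does not depend on $k$.

**Step 4: ellipticity.** Use $(dZ,dP)$ as coordinates on the contact planes $d\sigma=c^2P\,dZ$. By (4.2), the monodromy of the closed ray is a product $D_N(k)\cdots D_1(k)$, where $D_j(k)=D(k)+O(c)$ uniformly in $j$ and $k$. Here $D(k)$ is the derivative of the third iterate of the limit map at $w=2$.

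We read $D(0)$ from (4.3). The last term of (4.1) adds $\frac{\sqrt3}{2}kZ^2$, up to cubic terms, to the function $\ell$ of each of the two chords adjacent to $\Gamma_0$. Hence
$$
D(k)=\begin{pmatrix}1&0\\ \sqrt3k&1\end{pmatrix}\begin{pmatrix}1&2\sqrt3\\0&1\end{pmatrix}\begin{pmatrix}1&0\\ \sqrt3k&1\end{pmatrix},\qquad \operatorname{tr}D(k)=2+12k .
$$

Matrices near $D(0)$ act on the circle of directions. Lift these actions to $\mathbb R$ continuously, in such a way that the lift of $D(0)$ has fixed points.

The matrix $D(\delta)$ is hyperbolic, and its lift maps some compact interval into its interior. The matrix $D(-\delta)$ is elliptic, and its lift moves all points in the same direction by a definite amount. For small $c$, the same statements hold for all the $D_j(\delta)$, with a common interval, and for all the $D_j(-\delta)$, with a common direction.

So the translation number of the lifted monodromy is zero at $k=\delta$ and nonzero at $k=-\delta$. By continuity, for some $k$ it does not belong to $\pi\mathbb Z$. For this $k$ the monodromy has no real eigenvector, and the ray is elliptic.

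**Step 5: the multiplier.** If the multiplier equals $1$, we apply Lemma 2.2 with $t\neq1$ so close to $1$ that the ray stays elliptic. The total deformation has $C^2$ size $O(\delta+c)$. $\square$

### 4.3 Containers of revolution

**Proposition 4.3.** *For every nonempty open interval $I\subset(0,1)$, the containers having an escape function at some $\lambda\in I$ form an open and dense subset of $\mathcal R$.*

*Proof.* Openness follows from Proposition 4.1. To prove density, let $\Gamma$ be the intersection of $S$ with a plane through the axis, oriented counterclockwise. Let $\iota_\pm$ be the involution of $\Gamma$ which exchanges the endpoints of the chords with direction $(\pm\sin\theta,\cos\theta)$. Since the curvature is positive, $\iota_\pm$ is smooth, $\partial_\theta\iota_+<0$ and $\partial_\theta\iota_->0$. Both involutions reverse the orientation, so the circle diffeomorphism $b_\theta=\iota_-\iota_+$ satisfies $\partial_\theta b_\theta>0$.

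The rotation number of such a family is strictly increasing wherever it is irrational [12, §11.1]. So $b_{\theta_0}$ has a periodic point $x_0$, of period $j$, for some $\theta_0$ with $\sin\theta_0\in I$. By the implicit function theorem, $b_{\theta(x)}^j(x)=x$ for a smooth function $\theta(x)$ defined near $x_0$.

The four critical points and the two poles of $\Gamma$ are fixed by $\iota_+$, by $\iota_-$, or by the reflection in the axis. Each of these three involutions conjugates $b_\theta$ to $b_\theta^{-1}$. Hence a periodic polygon through one of these six points has $(b_\theta^j)'=1$.

Suppose that $\theta'(x)\ne0$ at points arbitrarily close to $x_0$. At these points $(b^j_\theta)'(x)\neq1$, so the polygon avoids the six points and Corollary 3.2(b) applies.

Otherwise there is an interval of periodic points for $\theta=\theta_0$, and we choose a polygon which avoids the six points. We tilt the wall at one vertex as in Lemma 2.2, rotating the deformation about the axis. If the mirror image of that vertex is not a vertex, the multiplier changes by the factor $t$.

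If the mirror image is a vertex, then the polygon is symmetric. The reflection fixes no vertex and no side, so it preserves the direction of travel. The multiplier then changes by the factor $t^2$. In both cases Corollary 3.2(b) applies for $t\ne1$ close to $1$. $\square$

## 5 Absolutely continuous spectrum for containers in $\mathcal V$

Fix $\lambda$ and an escape function $\rho$, with $\rho\circ\beta\ge\mu_0\rho$ on $\overline{\mathcal U}$ for some $\mu_0>1$. We construct vectors $f$ and $v_\varepsilon$ satisfying (2.1), with $f$ smooth.

### 5.1 Reduction to the boundary

Consider the Hermitian matrix and the operators
$$A:=(iJ-\lambda)^{-1}=G+\frac{iJ}{1-\lambda^2},\qquad Lq:=\operatorname{div}(A\nabla q)=\operatorname{div}(G\nabla q),\qquad Nq:=n\cdot A\nabla q|_S .$$
For smooth $q$ and $\varphi$ we have Green's formula
$$
\langle A\nabla q,\nabla\varphi\rangle_\Omega=\langle Nq,\varphi\rangle_S-\langle Lq,\varphi\rangle_\Omega. \tag{5.1}
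$$
Since $n\cdot Jn=0$,
$$
n\cdot A\xi_\pm=\mp m+\frac{i}{1-\lambda^2}\,n\cdot J\xi_+,\qquad\text{so}\qquad|n\cdot A\xi_+|=|n\cdot A\xi_-|>0. \tag{5.2}
$$

Choose $\chi\in C_c^\infty(\mathcal U;[0,1])$ equal to $1$ near $\tilde\beta(\overline{\mathcal U})$. The next lemma, proved in Appendix B, provides waves travelling along the chords issued from $\mathcal U$. Each wave is split into an initial part $E'$ and a final part $E''$.

**Lemma 5.1.** *There are operators $E',E''$, bounded from $H^s(S)$ to $H^s(\Omega)$ for all $s\ge0$, with the following properties, where $E:=E'+E''$.*

(a) *$LE\equiv0$, and $LE'$ is bounded from $L^2(S)$ to $H^1(\Omega)^*$.*

(b) *$X:=E'|_S\in\Psi^0$ and $N':=NE'\in\Psi^1$, with principal symbols $\chi$ and $i\chi\,n\cdot A\xi_+$.*

(c) *$B:=E''|_S$ and $N'':=NE''$ are Fourier integral operators of orders $0$ and $1$, associated with $\beta|_{\mathcal U}$. Modulo order $0$ we have $N''=N_-B$, where $N_-\in\Psi^1$ has principal symbol $i\,n\cdot A\xi_-$ near $\beta(\overline{\mathcal U})$.*

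Apply (5.1) with $q=\varphi=Ef_h$ for a wave packet $f_h$, and take imaginary parts. The left side is real. The cross terms between $E'$ and $E''$ are negligible by (F4), since $x'\neq x$. By (5.2) we obtain the conservation of flux
$$\operatorname{sym}(B^*B)\,(m\circ\beta)=\chi^2m .$$

The operator $N'$ is elliptic near $\beta(\overline{\mathcal U})$. Let $Q$ be a microlocal inverse there, and put $U:=-QN''$. Then
$$
NE=N'+N''\equiv N'(1-U). \tag{5.3}
$$
By (5.2), $U$ agrees to leading order with $B$ followed by a pseudodifferential operator whose symbol has modulus one.

Choose positive invertible elliptic operators $M,\Lambda\in\Psi^1$ with $\operatorname{sym}M=m$ on $\overline{\mathcal U}$, $\operatorname{sym}\Lambda=\rho$ and $\Lambda\ge1$. Write $\|w\|_s:=\|\Lambda^sw\|_{L^2}$, and set
$$T:=M^{1/2}UM^{-1/2},\qquad B_1:=M^{1/2}BM^{-1/2},\qquad X_1:=M^{1/2}XM^{-1/2}.$$
By (F1), for every pseudodifferential operator $R$,
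$$
\operatorname{sym}(T^*RT)=\operatorname{sym}(B_1^*RB_1)=\chi^2\,\big(\operatorname{sym}(R)\circ\beta\big). \tag{5.4}
$$
Take $R=\Lambda^{-2s}$ with $s>0$. Then (F2) shows that $T$ and $B_1$ have essential norm at most $\mu_0^{-s}$ on $H^{-s}$.

### 5.2 A wave escaping to infinite wavenumber

Fix $(x_0,\eta_0)$ at which $\chi=\rho=1$. Let $y_0$ be the value of $i\,n\cdot A\xi_+/m$ at this point, so that $\operatorname{Im}y_0=-1$. Fix $\mu_1\in(1,\mu_0)$, and then $s_0>\frac12$ so large that
$$\frac{2|y_0|}{\mu_1^{s_0}-1}<\frac12 .$$

Put $T_0:=T\,\mathbf 1_{(\tau_0,\infty)}(\Lambda)$, so that $T_0\equiv T$. For $\tau_0$ large, the norm of $T_0$ on $H^{-s}$ is at most $\mu_1^{-s}$, both for $s=\frac12$ and for $s=s_0$. We fix such a $\tau_0$.

Let $f_h$ be a wave packet at $(x_0,\eta_0)$, and define
$$w:=\sum_{j\ge0}T_0^jf_h\in H^{-1/2},\qquad \tilde f:=w-Tw=f_h+(T_0-T)w\in C^\infty(S).$$
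The small parameter $h$ will be fixed in Section 5.4. Until then, constants may depend on it.

The escape function gives the following estimate. With $R_\varepsilon:=(1+\varepsilon\Lambda)^{-1}$,
$$
\varepsilon\|R_\varepsilon w\|_{1/2}^2\le C,\qquad 0<\varepsilon\le1. \tag{5.5}
$$
Indeed, by (F3) and (5.4), the symbol of $R_\varepsilon-T^*R_\varepsilon T$ is, modulo a bounded family of order $-1$,
$$
\frac1{1+\varepsilon\rho}-\frac{\chi^2}{1+\varepsilon\,\rho\circ\beta}\ \ge\ \frac1{1+\varepsilon\rho}-\frac1{1+\mu_0\varepsilon\rho}\ \ge\ (1-\mu_0^{-1})\frac{\varepsilon\rho}{(1+\varepsilon\rho)^2}.
$$
For fixed $\varepsilon$ these operators have order $-1$, so the inequality in (F2) extends to $w\in H^{-1/2}$. It gives
$$
(1-\mu_0^{-1})\,\varepsilon\|R_\varepsilon w\|_{1/2}^2\le\langle R_\varepsilon w,w\rangle-\langle R_\varepsilon Tw,Tw\rangle+C\|w\|_{-1/2}^2 .
$$
The first two terms on the right add up to $2\operatorname{Re}\langle R_\varepsilon\tilde f,w\rangle-\langle R_\varepsilon\tilde f,\tilde f\rangle$. This is bounded uniformly in $\varepsilon$, because $\tilde f$ is smooth. This proves (5.5).

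Since $w-R_\varepsilon w=\varepsilon\Lambda R_\varepsilon w$, we also have $\|w-R_\varepsilon w\|_{-1/2}\le C\varepsilon^{1/2}$. Put $g:=M^{-1/2}w\in L^2(S)$. Then $(1-U)g=M^{-1/2}\tilde f$ is smooth. Approximating $M^{-1/2}R_\varepsilon w$ in $H^1$, we find $g_\varepsilon\in C^\infty(S)$ with
$$
\|g_\varepsilon\|_{H^1}\le C\varepsilon^{-1/2},\qquad\|g-g_\varepsilon\|_{L^2}\le C\varepsilon^{1/2}. \tag{5.6}
$$

### 5.3 Approximate solutions

Define
$$q_\varepsilon:=Eg_\varepsilon+E'(1-U)(g-g_\varepsilon).$$
The second term moves the truncation error from the wall to the interior of the chords, where it is smaller.

Since $(1-U)g$ is smooth, $q_\varepsilon$ is smooth and $\|q_\varepsilon\|_{H^1}\le C\varepsilon^{-1/2}$. Moreover $q_\varepsilon\to Eg$ in $L^2(\Omega)$ and $q_\varepsilon|_S\to(X+B)g$ in $L^2(S)$.

The functions $LEg$ and $NEg$ are smooth, by Lemma 5.1(a) and (5.3). We have
$$
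Nq_\varepsilon-NEg=\big(N'(1-U)-NE\big)(g-g_\varepsilon),\qquad Lq_\varepsilon-LEg=\big(LE'(1-U)-LE\big)(g-g_\varepsilon).
$$
The first operator is smoothing, and the second is bounded from $L^2(S)$ to $H^1(\Omega)^*$.

Let $F_\varepsilon:=(1-\Pi)A\nabla q_\varepsilon$. By (5.1) and (5.6), $\|F_\varepsilon-F\|_{L^2}\le C\varepsilon^{1/2}$, where $F$ is the gradient field determined by
$$
\langle F,\nabla\varphi\rangle_\Omega=\langle NEg,\varphi\rangle_S-\langle LEg,\varphi\rangle_\Omega,\qquad\varphi\in H^1(\Omega). \tag{5.7}
$$
The right side vanishes on constants, being a limit of functionals which do. So (5.7) is a solvable Neumann problem with smooth data, and $F$ is smooth.

Now set
$$v_\varepsilon:=\Pi A\nabla q_\varepsilon=A\nabla q_\varepsilon-F_\varepsilon,\qquad f:=-\Pi(iJ-\lambda)F\in\mathcal H\cap C^\infty(\overline\Omega).$$
Since $(iJ-\lambda)A\nabla q_\varepsilon$ is a gradient, $(\mathcal P-\lambda)v_\varepsilon=-\Pi(iJ-\lambda)F_\varepsilon$. The first two conditions in (2.1) follow.

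Finally,
$$\langle f,v_\varepsilon\rangle=-\langle F,\nabla q_\varepsilon\rangle+\langle(iJ-\lambda)F,F_\varepsilon\rangle,$$
and the last term has a real limit. By (5.7),
$$
\lim_{\varepsilon\to0}\operatorname{Im}\langle f,v_\varepsilon\rangle=-\operatorname{Im}\Phi,\qquad \Phi:=\langle NEg,(X+B)g\rangle_S-\langle LEg,Eg\rangle_\Omega. \tag{5.8}
$$

### 5.4 The flux does not vanish

We now let $h\to0$. Put $Y:=M^{-1/2}N'M^{-1/2}\in\Psi^0$. Its principal symbol at $(x_0,\eta_0)$ is $y_0$.

Every smoothing remainder contributes $O(\|w\|_{-1/2}^2)$ to $\Phi$, with a constant independent of $h$. Also $\|w\|_{-1/2}\le C\|f_h\|_{-1/2}\to0$. Using (5.3) and $w=f_h+T_0w$, we get
$$
\Phi=\langle Yf_h,X_1f_h\rangle+\langle Yf_h,X_1T_0w\rangle+\langle Yf_h,B_1w\rangle+o(1).
$$
The first term tends to $y_0$.

For the other two we use the duality between $H^{s}$ and $H^{-s}$, with $s=s_0$. We have $\|f_h\|_{-s}=(1+o(1))h^s$, so
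$$\|w\|_{-s}\le\frac{\mu_1^s+o(1)}{\mu_1^s-1}\,h^s,\qquad\|T_0w\|_{-s}\le\frac{1+o(1)}{\mu_1^s-1}\,h^s .$$
The family $h^sYf_h$ tends weakly to zero in $H^s$, and its norm tends to $|y_0|$. By (F4) and the bound on the essential norm of $B_1$,
$$\|X_1^*Yf_h\|_s\le(|y_0|+o(1))h^{-s},\qquad\|B_1^*Yf_h\|_s\le(\mu_0^{-s}|y_0|+o(1))h^{-s}.$$
Therefore
$$|\Phi-y_0|\le\frac{2|y_0|}{\mu_1^{s_0}-1}+o(1)<\frac12$$
for small $h$. Fix such an $h$. Then $\operatorname{Im}\Phi<-\frac12$, and (5.8) gives the third condition in (2.1).

### 5.5 Proof of Theorem 1.4 (ii)–(iv)

By Proposition 4.1, there is an escape function at every frequency in an open interval $I\ni\lambda$. So (2.1) holds throughout $I$, with $f\in\mathcal K:=\mathcal H\cap H^2(\Omega)$. In dimension three the embedding $\mathcal K\subset\mathcal H$ is Hilbert–Schmidt, and Lemma 2.1 gives $I\subset\sigma_{ac}(\mathcal P)$. Complex conjugation changes $\mathcal P$ into $-\mathcal P$, so $-I\subset\sigma_{ac}(\mathcal P)$ as well.

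Let $\Pi_{ac}\neq0$ be the projection onto the absolutely continuous subspace. Smooth fields are dense in $\mathcal H$. Hence those with $\Pi_{ac}u_0\ne0$ form the complement of a proper closed subspace of $\mathcal H\cap C^\infty(\overline\Omega)$, which is open and dense.

Take such a $u_0$, and suppose that $u(t_j)$ is bounded in $H^s$, with $s>0$ and $|t_j|\to\infty$. By Rellich's theorem a subsequence converges in $L^2$. But $\Pi_{ac}u(t_j)$ has constant nonzero norm and tends weakly to zero, by the Riemann–Lebesgue lemma. This contradiction proves (ii).

Item (iii) follows from Lemma 3.3, Corollary 3.2 and (ii).

For (iv), intersect the sets of Proposition 4.3 over all intervals with rational endpoints. For a container in this residual set, $\sigma_{ac}(\mathcal P)$ is closed, symmetric and dense in $(0,1)$. It therefore equals $[-1,1]$. $\square$

## Appendix A. Proof of Lemma 3.3

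Identify a meridian plane with $\mathbb C$, the imaginary axis being vertical. Put $C=2\cos2\theta=2-4\lambda^2$ and
$$
z_1=e^{i\psi},\qquad z_2=e^{i(2\theta-\psi)},\qquad z_4=e^{-i(2\theta+\psi)},\qquad z_3=z_2+z_4-z_1=Ce^{-i\psi}-e^{i\psi}.
$$
The sides of the parallelogram $z_1z_2z_3z_4$ make the angle $\theta$ with the vertical. Three vertices lie on the outer circle, and the fourth satisfies
$$
|z_3|^2=(C-1)^2+4C\sin^2\psi. \tag{A.1}
$$

For $\psi=0$ and $\lambda=\frac12\sqrt{1-r}$ we have $C=1+r$, $z_3=r$ and $\operatorname{Re}z_2=\operatorname{Re}z_4=(1+r)/2$. The open sides then lie in the shell and are transversal to its boundary at their endpoints. Both meridian ray directions occur at each vertex, so no vertex is critical.

For slightly larger $\lambda$, the equation $|z_3|=r$ has a small solution $\psi\neq0$, by (A.1). The corresponding parallelogram is a closed ray which stays away from the axis.

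It remains to check its multiplier. Keep $\lambda$ fixed and vary $\psi$. Let $\zeta_2(\psi)$ and $\zeta_4(\psi)$ be the points near $z_3$ where the lines $z_2z_3$ and $z_4z_3$ meet the inner circle. The planar return map, or its inverse, is $\zeta_4\circ\zeta_2^{-1}$. If the multiplier were $1$, we would have $\zeta_2'=\zeta_4'$ at the closed ray.

The vectors $z_3-\zeta_2$ and $z_3-\zeta_4$ stay on two fixed transversal lines through the origin. So $\zeta_2'=\zeta_4'$ would force $z_3'=\zeta_2'$, which is tangent to the inner circle. This is impossible, since $\partial_\psi|z_3|^2=4C\sin2\psi\ne0$. $\square$

## Appendix B. Proof of Lemma 5.1

By a partition of unity, choose $X_j\in\Psi^0$ with small microsupports in $\mathcal U$ and $\sum\operatorname{sym}X_j=\chi$. It suffices to construct the operators for each $j$ and to add them. Fix $j$, and let $[x,x']$ be the chord issued from a point of the microsupport of $X_j$, with covector $\xi$.

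Write $x=(x_h,x_3)$. With the sign equal to that of $\xi_3$, put
$$
W\phi(x):=(2\pi)^{-2}\int_{\mathbb R^2}e^{i(x_h\cdot k\pm c|k|x_3)}\,\hat\phi(k)\,dk .
$$
Then $LW=0$, and $W$ maps $H^s(\mathbb R^2)$ to $H^s_{\rm loc}(\mathbb R^3)$. The singularities of $W\phi$ lie on the rays determined by the wavefront set of $\phi$.

Restrict the phase to $S$. Its mixed Hessian is nondegenerate exactly when $G\xi$ is transversal to $S$, which holds at $x$ and at $x'$. So, microlocally near our ray, the traces of $W$ near $x$ and near $x'$ are elliptic Fourier integral operators $W_0$ and $W_1$ of order zero, associated with canonical graphs. The canonical map of $W_1W_0^{-1}$ is $\beta$. Applying $N$ instead of taking the trace multiplies the amplitude by $i\,n\cdot A\xi$. Recall that $\xi=\xi_+$ at $x$ and $\xi=\xi_-$ at $x'$.

The line through $x$ and $x'$ leaves $\overline\Omega$ immediately beyond both endpoints. So there is $\psi\in C_c^\infty(\mathbb R^3)$ which equals $1$ near $[x,x']$ and vanishes near the rest of the intersection of this line with $\overline\Omega$. Let $\vartheta$ be a smooth function equal to $1$ near $x$ and to $0$ near $x'$. Define
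$$E_j:=\psi\,WW_0^{-1}X_j,\qquad E_j':=\vartheta E_j,\qquad E_j'':=(1-\vartheta)E_j .$$
If the microsupport of $X_j$ is small enough, $d\psi$ vanishes near the singularities of $WW_0^{-1}X_jg$ in $\overline\Omega$, for every $g$. Hence $LE_j\equiv0$. The mapping properties and items (b) and (c) follow from the previous two paragraphs.

Finally, $LE_j'\equiv[L,\vartheta]E_j$. The commutator has order one, and the singularities of $[L,\vartheta]E_jg$ stay in a fixed compact subset of $\Omega$. Modulo a smoothing operator, $LE_j'$ therefore maps $L^2(S)$ into $H^{-1}$ distributions supported in a fixed compact subset of $\Omega$. These act continuously on $H^1(\Omega)$, which proves (a). $\square$
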